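\documentclass[11pt]{amsart}
\usepackage{amssymb,url}

\title{Digit changes and rational approximations of $\pi$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Ical}{\mathcal{I}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Wcal}{\mathcal{W}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dc}{\operatorname{dc}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{corollary}{Corollary}

\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\begin{document}

\begin{abstract}
We show that, in every integer base, the first $n$ digits of $\pi$ contain at least $c(\log n)^{3/2}/\log\log n$ changes of digit once $n$ is large. We also show that the inequality $|\pi-p/q|<q^{-2-\eps}$ has $O(\eps^{-3}\log^2(1/\eps))$ solutions. All constants are effectively computable, and the same results hold for logarithms and arctangents of rational numbers.
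\end{abstract}

\maketitle

\section*{Introduction}

The digits of $\pi$ are expected to behave like a random sequence, but it is difficult even to show that many of them are non-zero. For a real irrational number $\xi$ and an integer $b\geq 2$, write $\xi=\lfloor\xi\rfloor+\sum_{k\geq 1}d_kb^{-k}$ with integers $0\leq d_k<b$, and let
$$\dc(n,\xi,b)=\#\{1\leq k\leq n: d_k\neq d_{k+1}\}$$
count the changes of digit. At least $\frac12\dc(n,\xi,b)$ of the first $n+1$ digits are non-zero. A long run of equal digits produces a good rational approximation, and so Mahler's irrationality measure \cite{mahler} gives $\dc(n,\pi,b)\gg\log n$. Improving the measure improves only the implied constant.

In September 2026, OpenAI \cite{openai} proved the analogue of Roth's Theorem for $\pi$: for each $\eps>0$, the inequality $|\pi-p/q|<q^{-2-\eps}$ has finitely many solutions. Liu, Jiang, and Zhang \cite{ljz} extended this to logarithms of positive rational numbers, and Chudnovsky \cite{chudnovsky} treated arctangents, among other numbers. Analogues for $\pi$ of Ridout's Theorem have since appeared \cite{baseb, ridoutpi}, and they imply that $\dc(n,\pi,b)/\log n\to\infty$. The interpolation theorem of \cite{openai}, on which the results for $\pi$ rest, requires the heights of the approximations to exceed a succession of unspecified thresholds. It therefore supplies neither a rate in this limit nor an explicit bound for the number of solutions of the inequality. We obtain both.

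Call a real number $\xi\neq 0$ \emph{logarithmic} if $e^{\gamma\xi}\in\QQ(\ii)$ for some non-zero $\gamma\in\ZZ[\ii]$. Examples are $\pi$, the numbers $\log x$ for positive rational $x\neq 1$, and the numbers $\arctan x$ for rational $x\neq 0$. Logarithmic numbers are transcendental, by the Hermite--Lindemann Theorem.

\begin{theorem}\label{th:digits}
Let $\xi$ be a logarithmic number, and let $b\geq 2$. There are effectively computable constants $c>0$ and $n_*$, depending only on $\xi$ and $b$, such that for all $n\geq n_*$,
$$\dc(n,\xi,b)\geq c\,\frac{(\log n)^{3/2}}{\log\log n}.$$
\end{theorem}

We know of no earlier bound in the literature of the form $(\log n)^{1+\delta}$, with $\delta>0$, for the digits of $\pi$ or of $\log 2$. The second result concerns approximations with arbitrary denominators.

\begin{theorem}\label{th:count}
Let $\xi$ be a logarithmic number. There is an effectively computable $C=C(\xi)$ such that, for $0<\eps\leq\frac12$, the inequality
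\begin{equation}\label{eq:roth}
\left|\xi-\frac pq\right|<q^{-2-\eps}
\end{equation}
has at most $C\eps^{-3}\log^2(1/\eps)$ solutions in coprime integers $p$, $q$ with $q\geq 1$. Moreover, the denominators $q_n$ of the convergents to $\xi$ satisfy
$$\log\log q_n\leq C(n\log n)^{2/3}\qquad(n\geq 3).$$
\end{theorem}

For algebraic numbers, the first results of this kind are due to Davenport and Roth \cite{davroth}. The exponents $3/2$ and $2/3$ above are the ones obtained for algebraic numbers by Bugeaud and Evertse \cite{bugev} and by Adamczewski and Bugeaud \cite{adbug}, respectively. As in those papers, they come from a bound on the number of scales at which exceptional approximations can occur. Let $\Ecal(\xi,\eps)$ be the set of real $W\geq 1$ for which there are integers $p$, $q$ with
$$1\leq q\leq e^W\qquad\text{and}\qquad |\xi-p/q|\leq e^{-(2+\eps)W}.$$
Define $\Ecal_b(\xi,\eps)$ in the same way, but with $q$ restricted to powers of $b$, and with $1+\eps$ in place of $2+\eps$. The fractions need not be in lowest terms.

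\begin{theorem}\label{th:scales}
Let $\xi$ be a logarithmic number. There is an effectively computable $C=C(\xi)$ such that, for $0<\eps\leq\frac12$ and $b\geq 2$, each of the sets $\Ecal(\xi,\eps)$ and $\Ecal_b(\xi,\eps)$ is covered by at most $C\eps^{-2}\log^2(1/\eps)$ intervals of the form $[W,2W]$.
\end{theorem}

These results have clear limits. The true order of $\dc(n,\pi,b)$ should be $n$, and although we count the solutions of \eqref{eq:roth}, we do not bound the largest of them.

The overall scheme of the proof is that of \cite{openai}. One takes $m$ approximations of very different heights, interpolates weighted jets along logarithmic curves, and estimates the resulting determinant in the manner of Laurent \cite{laurent}. That this scheme reaches the exponent $1$ when the denominators are powers of $b$ was shown in \cite{baseb}. Our main addition is that the interpolation already holds when the ratios of consecutive logarithmic heights are at least $4(m+1)^4$. Together with a choice of parameters in which $m=O(\eps^{-2}\log(1/\eps))$, this gives Theorem~\ref{th:scales}. In the algebraic setting, polynomial ratios of this kind were obtained by Evertse \cite{evertse}, from Faltings' Product Theorem \cite{faltings}. No result of the recent preprints cited above is assumed in the proofs.

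We write $\NN=\{0,1,2,\dots\}$ and $x^+=\max\{x,0\}$. For a multi-index $\kappa$ we put $|\kappa|=\sum\kappa_i$ and $w\cdot\kappa=\sum w_i\kappa_i$, summing over the indices for which $\kappa_i$ is defined.

Section~\ref{sec:mult} contains the multiplicity estimate that is responsible for the polynomial ratios, and Section~\ref{sec:interp} turns it into an interpolation theorem. We prove Theorem~\ref{th:scales} in Section~\ref{sec:det}. In Section~\ref{sec:digits} we deduce Theorems~\ref{th:digits} and~\ref{th:count}.

\section{Multiplicities along curves}\label{sec:mult}

Fix $m\geq 1$, and set
$$\rho=4(m+1)^4,\qquad \sigma=\frac1{2(m+1)}.$$
In this section and the next, $w_0,\dots,w_m$, $v_0,\dots,v_m$, and $\theta$ are positive rational numbers satisfying
\begin{equation}\label{eq:weights}
\tfrac12\leq\theta\leq 1,\qquad v_0\leq w_0,\qquad v_i=w_i/\theta\ \text{ and }\ w_i\geq\rho w_{i-1}\quad(1\leq i\leq m).
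\end{equation}
The \emph{degree} of a polynomial in $X_0,\dots,X_m$ is computed with $X_i$ of weight $w_i$. We use the commuting derivations
$$D_0=X_0\frac{\partial}{\partial X_0}+\sum_{i=1}^m\frac{\partial}{\partial X_i},\qquad D_i=\frac{\partial}{\partial X_i}\quad(1\leq i\leq m),$$
none of which increases the degree. They form a frame for the tangent bundle of $U=\CC^*\times\CC^m$, with dual frame
$$\omega_0=\frac{dX_0}{X_0},\qquad\omega_i=dX_i-\frac{dX_0}{X_0}\quad(1\leq i\leq m).$$
We shall also work on $\CC^m$. There the index $0$ is omitted throughout, and $\omega_i=dX_i$.

\begin{lemma}\label{lem:mult}
Let $\Gamma$ be an irreducible algebraic curve in $U$, or in $\CC^m$. Let $H>0$, and let $F$ be a non-zero polynomial in the corresponding variables, of degree at most $H$. Suppose that $D^\kappa F$ vanishes on $\Gamma$ whenever $v\cdot\kappa\leq\sigma H$. Then in the first case $X_0$ is constant on $\Gamma$, and in the second case one of $X_1,\dots,X_m$ is constant on $\Gamma$.
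\end{lemma}

\begin{proof}
We begin as in the zero estimates of Philippon \cite{philippon} and Faltings \cite{faltings}. Put $\delta=\sigma/(m+1)$. For $0\leq h\leq m+1$, let $\mathfrak a_h$ be the ideal generated by the $D^\kappa F$ with $v\cdot\kappa\leq h\delta H$. Choose irreducible components $V_h$ of the zero sets of these ideals, in $U$ or $\CC^m$, such that
$$\Gamma\subseteq V_{m+1}\subseteq\dots\subseteq V_0.$$
Their dimensions lie between $1$ and $m$, so $V_h=V_{h+1}$ for some $h$. Call this variety $V$, let $c$ be its codimension, and note that $1\leq c\leq m$. Let $\Ocal$ be the local ring of the ambient space at the generic point of $V$, with maximal ideal $\pp$ and residue field $\CC(V)$. The map $f\mapsto(D_if\bmod\pp)_i$ identifies $\pp/\pp^2$ with a $c$-dimensional space $\Wcal$ of row vectors over $\CC(V)$.

Suppose that the conclusion is false. We claim that $\Wcal$ contains no standard basis vector. If it contained the $i$th, then $\omega_i$ would restrict to zero on $V$. On $\CC^m$ this makes $X_i$ constant on $V$, and hence on $\Gamma$. On $U$ it makes $dX_0/X_0$ equal on $V$ to $0$ or to $dX_i$. But $X_0$ is non-constant on some curve meeting the smooth locus of $V$, and on the smooth projective model of that curve $dX_0/X_0$ has a non-zero residue, which an exact differential cannot have. This proves the claim.

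Let $I=\{i_1<\dots<i_c\}$ be the set of positions at which a vector of $\Wcal$ can have its first non-zero entry. Let $J=\{j_1<\dots<j_c\}$ be the corresponding set for the last non-zero entry. Then $\Wcal$ projects isomorphically onto the coordinates in $I$, and also onto those in $J$. The vectors of $\Wcal$ vanishing before position $i_l$ form a space of dimension $c-l+1$, and those vanishing after position $j_l$ form a space of dimension $l$. These spaces share a non-zero vector, which by the claim has at least two non-zero entries. Thus $i_l<j_l$ for \emph{every} $l$. In particular $0\notin J$, and \eqref{eq:weights} gives
\begin{equation}\label{eq:gain}
\prod_{j\in J}w_j\geq\left(\frac\rho2\right)^c\prod_{i\in I}v_i.
\end{equation}

We now estimate the length $\ell$ of $\Ocal/\mathfrak a_h\Ocal$ from both sides. Choose $f_i\in\pp$, for $i\in I$, such that the matrix $(D_if_{i'})_{i,i'\in I}$ is the identity modulo $\pp$. List the $\kappa\in\NN^I$ with $v\cdot\kappa\leq\delta H$ as $\kappa^{(1)},\dots,\kappa^{(r)}$, in order of non-decreasing $|\kappa|$. By Leibniz's rule, the sets
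$$\mathfrak b_k=\{g\in\Ocal: D^{\kappa^{(l)}}g\in\pp\text{ for all }l\leq k\}\qquad(0\leq k\leq r)$$
are ideals, and the monomial $f^{\kappa^{(k)}}$ lies in $\mathfrak b_{k-1}$ but not in $\mathfrak b_k$. Since $\mathfrak a_{h+1}\subseteq\pp$, we have $\mathfrak a_h\subseteq\mathfrak b_r$. Comparing $r$ with the volume of a simplex, we obtain
\begin{equation}\label{eq:lengthlower}
\ell\geq r\geq\frac1{c!}\prod_{i\in I}\frac{\delta H}{v_i}.
\end{equation}

Next, the $X_i$ with $i\notin J$ are algebraically independent on $V$. Indeed, a non-trivial relation $g$ among them satisfies $D_jg=0$ for $j\in J$, so its image in $\Wcal$ is zero. All partial derivatives of $g$ then vanish on $V$, which is impossible if $g$ has least total degree. Hence $\Ocal$ is the local ring of a closed point of affine $c$-space over $\CC(X_i:i\notin J)$, with coordinates $X_j$, $j\in J$. This point is an isolated common zero of the generators of $\mathfrak a_h$, and so of $c$ general linear combinations of them. Each of these has ordinary degree at most $H/w_j$ in $X_j$. By B\'ezout's inequality, $c$ hypersurfaces of multidegree $(e_1,\dots,e_c)$ in $(\PP^1)^c$ meet with length at most $c!\,e_1\cdots e_c$ at an isolated point of their intersection (see \cite[\S12.2]{fulton}). Therefore
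\begin{equation}\label{eq:lengthupper}
\ell\leq c!\prod_{j\in J}\frac H{w_j}.
\end{equation}

Together, \eqref{eq:gain}, \eqref{eq:lengthlower}, and \eqref{eq:lengthupper} give $(\rho/2)^c\leq(c!)^2\delta^{-c}\leq(m^2/\delta)^c$. This says that $\rho\leq 4m^2(m+1)^2$, a contradiction.
\end{proof}

\begin{remark}
The estimates for $\ell$ lose a factor that is exponential in $c$. A polynomial value of $\rho$ suffices because \eqref{eq:gain} recovers one factor of $\rho$ for each unit of codimension.
\end{remark}

\section{Interpolation at many points}\label{sec:interp}

Let $P_s=(x_{s0},\dots,x_{sm})$, for $0\leq s<K$, be points of $U$. We assume that, for each $i\geq 1$, the $K$ numbers $x_{si}$ are distinct, and that
\begin{equation}\label{eq:volume}
K\theta^m\,\frac{w_0}{v_0}\leq\frac13.
\end{equation}
Near $P_s$ we use the analytic coordinates $t,u_1,\dots,u_m$ defined by
\begin{equation}\label{eq:coords}
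X_0=x_{s0}(1+t),\qquad X_i=x_{si}+u_i+\log(1+t).
\end{equation}
For $j\in\NN$ and $\beta\in\NN^m$, the \emph{weight} of $t^ju^\beta$ is $v_0j+v\cdot\beta$. We write $\ord_sF$ for the least weight occurring in the expansion of $F$ at $P_s$. In these coordinates $D_0=(1+t)\partial/\partial t$ and $D_i=\partial/\partial u_i$, so
$$\ord_sD^\kappa F\geq\ord_sF-v\cdot\kappa.$$

For an irreducible curve $\Gamma\subseteq U$, set
\begin{align*}
\deg\Gamma&=\sum_x\max_{0\leq i\leq m}\left(-\frac{\ord_xX_i}{w_i}\right)^+,\\
\mu(\Gamma)&=\sum_s\ \sum_{x\mapsto P_s}\min\left\{\frac{\ord_xt}{v_0},\frac{\ord_xu_1}{v_1},\dots,\frac{\ord_xu_m}{v_m}\right\}.
\end{align*}
Here $x$ runs over the points of the smooth projective model of $\Gamma$, and $\ord_x$ is the usual order of vanishing. If a polynomial $G$ does not vanish identically on $\Gamma$, then comparing its zeros with its poles gives
\begin{equation}\label{eq:zerospoles}
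\mu(\Gamma)\min_s\ord_sG\leq\deg G\cdot\deg\Gamma.
\end{equation}

\begin{lemma}\label{lem:curves}
Every irreducible curve $\Gamma\subseteq U$ satisfies $\deg\Gamma\geq(1+\sigma)\mu(\Gamma)$.
\end{lemma}

\begin{proof}
Suppose not. The conditions $\ord_sF\geq(1+2\sigma)H$, for all $s$, are linear in $F$. As $H\to\infty$, the ratio of their number to the number of monomials of degree at most $H$ tends to
$$(1+2\sigma)^{m+1}K\theta^m\frac{w_0}{v_0}<\frac e3<1.$$
So for large $H$ they have a non-zero solution $F$ of degree at most $H$. By \eqref{eq:zerospoles}, $D^\kappa F$ vanishes on $\Gamma$ whenever $v\cdot\kappa\leq\sigma H$. Lemma~\ref{lem:mult} shows that $X_0$ is constant on $\Gamma$.

Thus $\Gamma$ lies in a copy of $\CC^m$, on which $t=0$ near each $P_s$ that it contains. We repeat the argument in this copy of $\CC^m$, using polynomials in $X_1,\dots,X_m$ and their expansions in $u_1,\dots,u_m$. This is possible because $K\theta^m\leq\frac13$. The second case of Lemma~\ref{lem:mult} shows that some $X_i$ with $i\geq 1$ is constant on $\Gamma$. Since $\mu(\Gamma)>0$, it follows that $\Gamma$ contains exactly one of the points $P_s$.

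Choose $j\geq 1$ with $X_j$ non-constant on $\Gamma$. Comparing the zeros and poles of $u_j=X_j-x_{sj}$ gives $v_j\mu(\Gamma)\leq w_j\deg\Gamma$, that is, $\mu(\Gamma)\leq\theta\deg\Gamma$. But $\theta^m\leq\frac13$ and $(1+\sigma)^m<3$, so $(1+\sigma)\theta<1$. This contradicts our supposition.
\end{proof}

The following is a version of \cite[Theorem~2.1]{openai} with explicit conditions on the weights.

\begin{proposition}\label{prop:interp}
Assume \eqref{eq:weights} and \eqref{eq:volume}, and let the points $P_s$ be as above. There are arbitrarily large integers $H$ such that the coefficients of weight less than $H$, in the expansions at all of the $P_s$, may be prescribed arbitrarily for a polynomial of degree at most $H$.
\end{proposition}

\begin{proof}
Choose a positive integer $H_0$ such that every $H_0/w_i$ and $H_0/v_i$ is an integer. The monomials of degree at most $H_0$ embed $\CC^{m+1}$ in a projective space. Let $Y$ be the closure of the image, and let $\Lcal=\Ocal_Y(1)$. Let $\Ical$ be the ideal sheaf that is trivial away from the $P_s$, and whose completion at $P_s$ is generated by $t^{H_0/v_0}$ and the $u_i^{H_0/v_i}$. Let $f:Y'\to Y$ be the blow-up of $\Ical$, with exceptional divisor $E$.

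We claim that $f^*\Lcal-(1+\sigma)E$ is nef. It has positive degree on curves contracted by $f$, since $-E$ is relatively ample, and also on curves disjoint from $E$. Any other irreducible curve is the strict transform of the closure of a curve $\Gamma\subseteq U$. On it, $f^*\Lcal$ has degree $H_0\deg\Gamma$ and $E$ has degree $H_0\mu(\Gamma)$. The claim now follows from Lemma~\ref{lem:curves}.

For small rational $\tau>0$ the class $f^*\Lcal-\tau E$ is ample. The sum of a nef class and an ample class is ample \cite[\S1.4]{laz}, and so $f^*\Lcal-E$ is ample. For all large $k$, we have
$$H^1(Y,\Lcal^k\otimes\Ical^k)=H^1\bigl(Y',f^*\Lcal^k(-kE)\bigr)=0,$$
by \cite[Lemma~5.4.24]{laz} and Serre's vanishing theorem. Hence $H^0(Y,\Lcal^k)$ surjects onto $H^0(Y,\Lcal^k\otimes\Ocal_Y/\Ical^k)$. For large $k$, every section of $\Lcal^k$ is the restriction of a form of degree $k$, and so is a polynomial of degree at most $kH_0$ in our sense. Finally, a local section of $\Ical^k$ at $P_s$ has no terms of weight less than $kH_0$. We may therefore take $H=kH_0$.
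\end{proof}

\section{The exceptional scales are few}\label{sec:det}

Let $\xi$ be logarithmic, and let $\gamma$ be as in the definition. Put $\lambda=\gamma\xi$ and $\alpha=e^\lambda$, and choose a positive integer $Q$ with $Q\alpha\in\ZZ[\ii]$. Fix an integer
$$c_1\geq 200\left(|\gamma|+|\lambda|+Q+|\xi|^{-1}\right).$$
For an integer $N\geq 10$, set
$$\eta=\frac1N,\qquad A=1-\eta,\qquad\theta=A^2+\eta^2,$$
so that $A-\theta=\eta-2\eta^2>0$. With a constant $c_2\geq 10$ to be chosen presently, set
\begin{gather*}
m=\lceil c_2N^2\log N\rceil,\qquad K=\left\lceil(m+1)N^6(A/\theta)^m\right\rceil,\\
R=c_1K,\qquad v_0=N^3,\qquad w_0=RN^3.
\end{gather*}
Since $A^2/\theta\leq 1-\eta^2$, we have
$$K\theta^m\frac{w_0}{v_0}=c_1K^2\theta^m\leq 4c_1(m+1)^2N^{12}\left(\frac{A^2}\theta\right)^m\leq 4c_1(m+1)^2N^{12-c_2}.$$
We choose $c_2$, in terms of $c_1$ alone, so that \eqref{eq:volume} holds for every $N\geq 10$. As $A/\theta\leq 1/A\leq e^{2\eta}$, we also have
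\begin{equation}\label{eq:sizes}
m\ll N^2\log N,\qquad\log\rho\ll\log N,\qquad\log w_0\ll N\log N,
\end{equation}
with effective constants depending only on $\xi$.

We treat two cases at once. In the \emph{general case}, $\Ecal=\Ecal(\xi,5\eta)$ and $\nu=2+5\eta$. In the \emph{base-$b$ case}, $\Ecal=\Ecal_b(\xi,5\eta)$ and $\nu=1+5\eta$.

\begin{proposition}\label{prop:nochain}
The set $\Ecal$ does not contain numbers $W_1,\dots,W_m$ with $W_1\geq\rho w_0$ and $W_i\geq 2\rho W_{i-1}$ for $2\leq i\leq m$.
\end{proposition}

Suppose that it does, and let $p_i/q_i$ be a fraction attached to $W_i$. We will construct a non-zero determinant and bound it from both sides. Put $w_i=\lceil W_i\rceil$ and $v_i=w_i/\theta$, so that \eqref{eq:weights} holds, and put $r_i=\gamma p_i/q_i$. Then
\begin{equation}\label{eq:approx}
q_i\leq e^{w_i},\qquad K|r_i-\lambda|\leq e^3|\gamma|Ke^{-\nu w_i}\leq\frac R8e^{-\nu w_i}.
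\end{equation}
Also $r_i\neq 0$, because $e^{-W_i}<1/c_1<|\xi|$. Proposition~\ref{prop:interp} therefore applies to the points
$$P_s=(\alpha^s,sr_1,\dots,sr_m)\qquad(0\leq s<K).$$
We let $H$ tend to infinity through the values that it provides, with all other data fixed. The symbol $o(\cdot)$ refers to this limit.

To control denominators, we truncate the logarithm in \eqref{eq:coords}. Put
$$\ell_i(t)=\sum_{1\leq k\leq v_i/v_0}\frac{(-1)^{k-1}t^k}k,\qquad g_i(t)=\ell_i(t)-\log(1+t).$$
Every term of $g_i$ has weight greater than $v_i$. The substitution $u_i\mapsto u_i+g_i(t)$ thus induces an automorphism of the ring of power series modulo terms of weight at least $H$.

Form the matrix whose rows are indexed by the triples $(s,j,\beta)$ with $0\leq s<K$ and $v_0j+v\cdot\beta<H$, whose columns are indexed by the $(l,a)\in\NN\times\NN^m$ with $w_0l+w\cdot a\leq H$, and whose entries are the coefficients of $t^ju^\beta$ in
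\begin{equation}\label{eq:entry}
\alpha^{sl}(1+t)^l\prod_{i=1}^m\bigl(sr_i+u_i+\ell_i(t)\bigr)^{a_i}.
\end{equation}
By Proposition~\ref{prop:interp} its rows are linearly independent. Let $L$ be their number, and let $\Delta$ be a non-zero $L\times L$ minor.

We record three lattice point counts. First,
$$L\sim\frac{K\theta^mH^{m+1}}{(m+1)!\,v_0w_1\cdots w_m}.$$
Second, each coordinate has mean $1/(m+2)$ on the standard simplex of dimension $m+1$, and so
\begin{equation}\label{eq:mean}
\sum_{\text{rows}}w\cdot\beta=\left(\frac{m\theta}{m+2}+o(1)\right)LH.
\end{equation}
Third, if $\Lambda$ is the number of $\kappa\in\NN^m$ with $w\cdot\kappa<AH$, then
\begin{equation}\label{eq:few}
\frac{H\Lambda}L=\frac{(m+1)v_0(A/\theta)^m}K+o(1)\leq\eta^3+o(1).
\end{equation}

\begin{lemma}\label{lem:upper}
In both cases,
$$\frac{\log|\Delta|}{LH}\leq-\nu(A-\theta)+4\eta^3+o(1).$$
\end{lemma}

\begin{proof}
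For each column of $\Delta$, write
$$e^{lz}\prod_{i=1}^m(z+y_i)^{a_i}=\sum_{k\in\NN}\sum_{\kappa\in\NN^m}C_{k,\kappa}(l,a)z^ky^\kappa,$$
and regard $C_{k,\kappa}$ as a row vector. Only $\kappa$ with $w\cdot\kappa\leq H$ occur. Cauchy's inequality on $|z|=R$, $|y_i|=1$ gives
\begin{equation}\label{eq:C}
|C_{k,\kappa}(l,a)|\leq R^{-k}e^{Rl}(R+1)^{|a|}.
\end{equation}
We recover \eqref{eq:entry} by substituting
$$z=s\lambda+\log(1+t),\qquad y_i=s(r_i-\lambda)+\bigl(u_i+g_i(t)\bigr).$$
Hence the row $(s,j,\beta)$ equals $\sum B_{k,\kappa}C_{k,\kappa}$, where the scalar $B_{k,\kappa}$ is the coefficient of $t^ju^\beta$ in $z^ky^\kappa$.

Expand $y^\kappa$ by the binomial theorem. A term containing $\prod_i(s(r_i-\lambda))^{\iota_i}$ also contains $\prod_i(u_i+g_i)^{\kappa_i-\iota_i}$. It can contribute to $B_{k,\kappa}$ only if $v\cdot(\kappa-\iota)<H$, and in that case $w\cdot\iota\geq(w\cdot\kappa-\theta H)^+$. On $|t|=\frac12$, $|u_i|=1$, we have $|u_i+g_i|\leq 2$ and $|z|\leq K|\lambda|+1\leq e^{-2}R$. Using \eqref{eq:approx}, Cauchy's inequality, and $R/8+2\leq R$, we obtain
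\begin{equation}\label{eq:B}
|B_{k,\kappa}|\leq 2^j(e^{-2}R)^kR^{|\kappa|}e^{-\nu(w\cdot\kappa-\theta H)^+}.
\end{equation}
Now $j\leq H/v_0$, $l\leq H/w_0$, and $|a|,|\kappa|\leq H/w_1\leq H/(2w_0)$. So each of $2^j$, $e^{Rl}$, and $R^{|\kappa|}(R+1)^{|a|}$ is at most $e^{\eta^3H}$. Setting
$$\phi(k,\kappa)=k+\nu(w\cdot\kappa-\theta H)^+,$$
we find from \eqref{eq:C} and \eqref{eq:B} that
$$|B_{k,\kappa}C_{k,\kappa}(l,a)|\leq e^{3\eta^3H}e^{-k}e^{-\phi(k,\kappa)}.$$

Expand $\Delta$ by multilinearity in the rows. A term is specified by one pair $(k,\kappa)$ for each row, and it vanishes unless these $L$ pairs are distinct. At most $H\Lambda$ pairs satisfy both $k<H$ and $w\cdot\kappa<AH$. Every other pair has $\phi(k,\kappa)\geq\nu(A-\theta)H$, because $\nu(A-\theta)\leq 1$. By \eqref{eq:few}, the sum of $\phi$ over $L$ distinct pairs is therefore at least
$$\Phi=\bigl(\nu(A-\theta)-\eta^3-o(1)\bigr)LH.$$
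It follows that
$$|\Delta|\leq L!\,e^{3\eta^3LH}e^{-\Phi}\Bigl(\sum_{k\in\NN}\ \sum_{w\cdot\kappa\leq H}e^{-k}\Bigr)^L.$$
Both $L$ and the double sum are bounded by a fixed power of $H$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:lower}
In the general case,
$$\frac{\log|\Delta|}{LH}\geq-(1-\theta)-\frac2m-5\eta^3-o(1).$$
In the base-$b$ case,
$$\frac{\log|\Delta|}{LH}\geq-(1-A)-6\eta^3-o(1).$$
\end{lemma}

\begin{proof}
Let $M_i$ be the least common multiple of the positive integers up to $v_i/v_0$. Then $M_i\ell_i\in\ZZ[t]$, and Chebyshev's estimate gives $\log M_i\leq 2v_i/v_0\leq 4\eta^3w_i$. Put
$$M=\prod_{(l,a)}Q^{Kl}M_1^{a_1}\cdots M_m^{a_m},$$
the product being over the columns of $\Delta$. Since $K\log Q\leq R=\eta^3w_0$, we have $\log M\leq 5\eta^3LH$.

The entry in row $(s,j,\beta)$ and column $(l,a)$ vanishes unless $a_i\geq\beta_i$ for all $i$. Otherwise it becomes a Gaussian integer on multiplication by $Q^{Kl}\prod_iM_i^{a_i}q_i^{a_i-\beta_i}$. As $\Delta\neq 0$, the numbers
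$$n_i=\sum_{\text{columns}}a_i-\sum_{\text{rows}}\beta_i$$
are non-negative, and $M\Delta\prod_iq_i^{n_i}$ is a non-zero Gaussian integer. By \eqref{eq:approx} and \eqref{eq:mean},
$$\sum_in_i\log q_i\leq\sum_in_iw_i\leq\left(1-\theta+\frac2m+o(1)\right)LH.$$
This proves the first inequality.

Now suppose that every $q_i$ is a power of $b$. For $0\leq s<K$, $0\leq k\leq H/w_0$, and $\kappa\in\NN^m$, define a row vector by
$$T_{s,k,\kappa}(l,a)=\alpha^{sl}\binom lk\prod_{i=1}^m\binom{a_i}{\kappa_i}(sr_i)^{a_i-\kappa_i},$$
where $0^0=1$, and where the entry is zero unless $a_i\geq\kappa_i$ for all $i$. By \eqref{eq:entry}, the row $(s,j,\beta)$ of $\Delta$ is a linear combination of the $T_{s,k,\kappa}$. The multiplier of $T_{s,k,\kappa}$ is the coefficient of $t^ju^\beta$ in $t^k\prod_i(u_i+\ell_i(t))^{\kappa_i}$, a rational number with denominator dividing $\prod_iM_i^{\kappa_i}$.

Expand $\Delta$ by multilinearity, discard the terms in which a triple $(s,k,\kappa)$ is repeated, and write each remaining determinant as a sum over permutations. Each non-zero product so obtained involves $L$ distinct triples, matched with the columns in such a way that $\kappa_i\leq a_i$. It becomes a Gaussian integer on multiplication by $M$ and by the product, over the $L$ matched pairs, of $\prod_iq_i^{a_i-\kappa_i}$. This last product is a power of $b$, and its logarithm is at most
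$$\sum w\cdot(a-\kappa)\leq LH-\sum w\cdot\kappa.$$

The number of triples with $w\cdot\kappa<AH$ is at most $K(H/w_0+1)\Lambda$, which is less than $H\Lambda$ for large $H$. By \eqref{eq:few}, any $L$ distinct triples therefore satisfy
$$\sum w\cdot\kappa\geq\bigl(A-\eta^3-o(1)\bigr)LH.$$
The largest of the powers of $b$ that arise is a multiple of all the others. Thus $b^hM\Delta$ is a non-zero Gaussian integer for some $h$ with
$$h\log b\leq\bigl(1-A+\eta^3+o(1)\bigr)LH,$$
and the second inequality follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nochain}]
A direct calculation gives
$$(2+5\eta)(A-\theta)-(1-\theta)=(1+5\eta)(A-\theta)-(1-A)=3\eta^2-10\eta^3.$$
Comparing Lemmas~\ref{lem:upper} and~\ref{lem:lower}, and letting $H\to\infty$, we obtain in either case
$$3\eta^2-10\eta^3\leq 10\eta^3+\frac2m.$$
But $\eta\leq\frac1{10}$ and $m\geq 20N^2$, so the left side is at least $2\eta^2$ and the right side is at most $1.1\,\eta^2$. This is a contradiction.
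\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:scales}]
Take $N=\lceil 5/\eps\rceil$. Then $N\geq 10$ and $5\eta\leq\eps$, so it suffices to cover $\Ecal$. Partition $[\rho w_0,\infty)$ into consecutive intervals of the form $[W,2\rho W)$. If $\Ecal$ met $2m$ of them, then a point of $\Ecal$ from every second one of those would give a sequence forbidden by Proposition~\ref{prop:nochain}. So $\Ecal$ lies in the union of $[1,\rho w_0]$ and fewer than $2m$ such intervals. By \eqref{eq:sizes}, this union is covered by $O(N^2\log^2N)$ intervals of the form $[W,2W]$.
\end{proof}

\begin{remark}
The size of $H$ required in Proposition~\ref{prop:interp} plays no part in the final bound. The constant in Theorem~\ref{th:scales} is computed from $c_1$ alone.
\end{remark}

\section{Digits and continued fractions}\label{sec:digits}

Define the \emph{logarithmic length} of an interval $[x,y]\subseteq[1,\infty)$ to be $\log(y/x)$, and that of an empty interval to be $0$. By Theorem~\ref{th:scales}, any family of disjoint intervals contained in $\Ecal(\xi,\eps)$, or in $\Ecal_b(\xi,\eps)$, has total logarithmic length $O(\eps^{-2}\log^2(1/\eps))$. All implied constants below are effective.

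\begin{proof}[Proof of Theorem~\ref{th:digits}]
The number $\xi'=(b-1)\xi$ is again logarithmic. Let $0<\eps\leq\frac12$, put $n_0=\lceil 1/\eps\rceil+1$, and suppose that $n>n_0$. Let $n_1<\dots<n_{h-1}$ be the integers $k$ with $n_0<k<n$ and $d_k\neq d_{k+1}$, and put $n_h=n$. Then $h\leq\dc(n,\xi,b)+1$.

For $0\leq j<h$, the digits of $\xi$ in positions $n_j+1,\dots,n_{j+1}$ are equal. Continuing this run forever changes $\xi$ by at most $b^{-n_{j+1}}$, and produces a rational number with denominator dividing $(b-1)b^{n_j}$. So there is an integer $p$ with
$$\left|\xi'-\frac p{b^{n_j}}\right|\leq b^{1-n_{j+1}}\leq b^{-n_{j+1}/(1+\eps)}.$$
Consequently $\Ecal_b(\xi',\eps)$ contains the disjoint, and possibly empty, intervals
$$\left[n_j\log b,\ \frac{n_{j+1}\log b}{(1+\eps)^2}\right]\qquad(0\leq j<h).$$
The $j$th has logarithmic length at least $\log(n_{j+1}/n_j)-2\eps$. Summing over $j$, we find a constant $c_3=c_3(\xi,b)\geq 1$ such that
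\begin{equation}\label{eq:digitsum}
\log n\leq 2\eps\dc(n,\xi,b)+c_3^2\eps^{-2}\log^2(1/\eps).
\end{equation}
This holds trivially for $n\leq n_0$ as well.

Now take $\eps=c_3\log\log n/\sqrt{\log n}$. For $n$ beyond an effective bound, we have $\eps\leq\frac12$ and $\log(1/\eps)\leq\frac12\log\log n$. The last term of \eqref{eq:digitsum} is then at most $\frac14\log n$, and so
$$\dc(n,\xi,b)\geq\frac3{8c_3}\cdot\frac{(\log n)^{3/2}}{\log\log n},$$
as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:count}]
The solutions of \eqref{eq:roth} with $x\leq q<2x$ lie in an interval of length $2x^{-2}$, and are at least $(2x)^{-2}$ apart. There are thus at most $9$ of them, and so $O(1/\eps)$ solutions have $q<4^{1/\eps}$.

If $p/q$ and $p'/q'$ are distinct solutions with $4^{1/\eps}\leq q\leq q'$, then
$$\frac1{qq'}\leq\left|\frac pq-\frac{p'}{q'}\right|<2q^{-2-\eps},$$
whence $q'>q^{1+\eps/2}$. So each interval $[W,2W]$ contains $\log q$ for at most $O(1/\eps)$ of these larger solutions. As $\log q\in\Ecal(\xi,\eps)$ for each of them, the first assertion follows from Theorem~\ref{th:scales}.

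For the second, let $p_k/q_k$ be the convergents to $\xi$, and put $x_k=\log\log q_k$ for $k\geq 3$. Since $|\xi-p_k/q_k|<(q_kq_{k+1})^{-1}$, the set $\Ecal(\xi,\eps)$ contains the disjoint intervals
$$\left[\log q_k,\ \frac{\log q_k+\log q_{k+1}}{2+\eps}\right]\qquad(k\geq 3).$$
By the inequality between the arithmetic and geometric means, the $k$th has logarithmic length at least $\frac12(x_{k+1}-x_k-\eps)$. Hence
$$x_n\leq x_3+n\eps+O\left(\eps^{-2}\log^2(1/\eps)\right),$$
and the choice $\eps=\frac12(n^{-1}\log^2n)^{1/3}$ gives $x_n\ll(n\log n)^{2/3}$.
\end{proof}

Theorem~\ref{th:scales} also allows $\eps$ to tend to zero with $q$. This gives a counterpart of Cugiani's theorem on algebraic numbers \cite{cugiani}.

\begin{corollary}
Let $\xi$ be a logarithmic number, and let $0<\tau<\frac12$. Suppose that $16\leq q_1<q_2<\cdots$ is an infinite sequence of integers, and that there are integers $p_j$ with
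$$\left|\xi-\frac{p_j}{q_j}\right|<q_j^{-2-(\log\log q_j)^{-\tau}}.$$
Then the ratios $\log q_{j+1}/\log q_j$ are unbounded.
\end{corollary}

\begin{proof}
Let $x$ be large. The numbers $\log q_j$ that do not exceed $e^x$ belong to $\Ecal(\xi,x^{-\tau})$. By Theorem~\ref{th:scales}, they are covered by $O(x^{2\tau}\log^2x)=o(x)$ intervals of the form $[W,2W]$. If the ratios were bounded, the number of intervals needed would be at least a fixed positive multiple of $x$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{adbug}
B.~Adamczewski and Y.~Bugeaud.
\newblock On the Maillet--Baker continued fractions.
\newblock {\em J. Reine Angew. Math.}, 606:105--121, 2007.

\bibitem{baseb}
The base-$b$ irrationality exponent of $\pi$ is one.
\newblock Preprint, arXiv:2612.06532, 2026.

\bibitem{bugev}
Y.~Bugeaud and J.-H. Evertse.
\newblock On two notions of complexity of algebraic numbers.
\newblock {\em Acta Arith.}, 133:221--250, 2008.

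\bibitem{chudnovsky}
G.~V. Chudnovsky.
\newblock Irrationality exponents of logarithmic numbers: values, quotients, and graded approximation.
\newblock Preprint, arXiv:2610.28079, 2026.

\bibitem{cugiani}
M.~Cugiani.
\newblock Sulla approssimabilit\`a dei numeri algebrici mediante numeri razionali.
\newblock {\em Ann. Mat. Pura Appl. (4)}, 48:135--145, 1959.

\bibitem{davroth}
H.~Davenport and K.~F. Roth.
\newblock Rational approximations to algebraic numbers.
\newblock {\em Mathematika}, 2:160--167, 1955.

\bibitem{evertse}
J.-H. Evertse.
\newblock An explicit version of Faltings' Product Theorem and an improvement of Roth's lemma.
\newblock {\em Acta Arith.}, 73:215--248, 1995.

\bibitem{faltings}
G.~Faltings.
\newblock Diophantine approximation on abelian varieties.
\newblock {\em Ann. of Math. (2)}, 133:549--576, 1991.

\bibitem{fulton}
W.~Fulton.
\newblock {\em Intersection theory}.
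\newblock Springer-Verlag, Berlin, second edition, 1998.

\bibitem{laurent}
M.~Laurent.
\newblock Sur quelques r\'esultats r\'ecents de transcendance.
\newblock {\em Ast\'erisque}, 198--200:209--230, 1991.

\bibitem{laz}
R.~Lazarsfeld.
\newblock {\em Positivity in algebraic geometry I}.
\newblock Springer-Verlag, Berlin, 2004.

\bibitem{ljz}
J.~Liu, K.~Jiang, and P.~Zhang.
\newblock Irrationality exponents of logarithms of positive rational numbers.
\newblock Preprint, arXiv:2610.10192, 2026.

\bibitem{mahler}
K.~Mahler.
\newblock On the approximation of $\pi$.
\newblock {\em Indag. Math.}, 15:30--42, 1953.

\bibitem{openai}
OpenAI.
\newblock The irrationality exponent of $\pi$ is $2$.
\newblock Preprint, 24 September 2026, \url{https://github.com/openai/math}.

\bibitem{philippon}
P.~Philippon.
\newblock Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs.
\newblock {\em Bull. Soc. Math. France}, 114:355--383, 1986.

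\bibitem{ridoutpi}
Ridout's theorem for $\pi$.
\newblock Preprint, arXiv:2612.11441, 2026.

\end{thebibliography}

\end{document}
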